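# Recognizing quivers of Kac–Moody type: mutation-acyclicity is decidable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that decides whether a quiver, or more generally a skew-symmetrizable integer matrix, is mutation equivalent to an acyclic one. The rank is part of the input and the entries are written in binary. Decidability was previously known only up to rank four. When the answer is yes, the algorithm finds the underlying Kac–Moody root system. We deduce that mutation equivalence to a mutation-acyclic matrix has the same complexity as graph isomorphism. The main geometric ingredient is a theorem on the axis of a Coxeter element in an arbitrary infinite irreducible Coxeter group.

## 1. Introduction

Let $B=(b_{ij})$ be an $n\times n$ integer matrix with $d_ib_{ij}=-d_jb_{ji}$ for some positive integers $d_i$. Draw an arrow $i\to j$ when $b_{ij}>0$. The matrix is *acyclic* if there is no oriented cycle, and *mutation-acyclic* if Fomin–Zelevinsky mutations take it to an acyclic matrix. Quivers are the skew-symmetric case. Mutation equivalence is always taken up to relabelling.

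Grant and Morigi [GM] start from a valued quiver that is known to be mutation equivalent to a Dynkin diagram. They put signs on its arrows, realize its vertices as a basis of roots, and recover the simple Lie algebra. Acyclic matrices play the role of Dynkin quivers for all symmetrizable Kac–Moody algebras. Beyond Dynkin type, however, the first question has been open: *does a given quiver come from a Kac–Moody root system at all, and if so from which one?*

### Previous results

- Rank three was settled by Assem–Blais–Brüstle–Samson [ABBS] and Beineke–Brüstle–Hille [BBH].
- Finite type was characterized by Barot–Geiss–Zelevinsky [BGZ], and can be recognized in polynomial time [DC].
- A descent procedure works for the classes of acyclic quivers with at least two arrows between every pair of vertices [Wa, FT].
- Necessary conditions in every rank are due to Seven [Se], Fomin–Neville [FN] and Neville [N].
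- In October 2026, Armstrong-Williams, Hirst, Jackson and Lee [AHJL] proved that mutation-acyclicity is decidable for quivers with **four** vertices. Their proof is computer-assisted. Their algorithm searches $O(h^{24})$ quivers, where $h$ is the largest multiplicity, a bound exponential in the input length. They also show that no semialgebraic criterion exists in any rank $n\ge4$.

Some related questions about mutation classes are NP-hard [So].

### New results

**Theorem A.** *There is a deterministic algorithm that decides whether a skew-symmetrizable integer matrix $B$ is mutation-acyclic, in time polynomial in $n$ and the bit length of the entries. If it is, the algorithm outputs an acyclic matrix $B^0$ mutation equivalent to $B$. It also outputs a basis $\beta_1,\dots,\beta_n$ of real roots of the Kac–Moody root system of $B^0$ with $|(\beta_i^\vee,\beta_j)|=|b_{ij}|$ for $i\ne j$.*

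**Corollary B.** *Mutation equivalence of two skew-symmetrizable matrices, at least one of which is mutation-acyclic, is decidable. This problem is polynomial-time Turing equivalent to graph isomorphism.*

**Theorem C.** *Let $c$ be a Coxeter element of an infinite irreducible Coxeter group of finite rank. The projectivized Tits cone contains an open line segment, lying in no wall, along which $c$ translates and which has the following property: for every open chamber that it meets, $c$ is the product of the reflections in the walls of that chamber, in some order.*

Theorem C was known for affine groups [PS] and in rank three [DPS]. Paolini asked whether Coxeter elements always have an axis with this property [P, Question 2.2 and the question following it]. Theorem C answers this when "axis" is understood in the Tits cone.

Mutation equivalence of two arbitrary quivers remains open.

### Method

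The algorithm performs no mutations. Descent by mutation is too slow even in rank three: for the oriented triangle with multiplicities $(2,N,N+1)$ it takes about $N$ steps.

Instead, we reconstruct an Euler form from $B$ alone (§4). This form determines a Coxeter element, and every chamber on its axis is an acyclic seed (§3). We then compute the walls of one such chamber by a fast reduction procedure (§5).

A number is called *small* if its absolute value is at most $2^{P(L)}$, where $L$ is the input length and $P$ is a universal polynomial. It is *moderate* if it and its reciprocal are small. All these polynomials are effective. Standard facts on root systems and Coxeter groups are taken from [K, H].

## 2. Slices and seed bases

Let $\Lambda\cong\mathbb Z^n$ carry an integer bilinear form $\langle\,,\rangle$, the *Euler form*. Put
$$(x,y)=\langle x,y\rangle+\langle y,x\rangle,\qquad d(x)=\langle x,x\rangle,\qquad s_\beta x=x-\frac{(\beta,x)}{d(\beta)}\beta .$$
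An ordered basis $\beta=(\beta_1,\dots,\beta_n)$ is *triangular* if all $d(\beta_i)>0$ and $\langle\beta_i,\beta_j\rangle=0$ for $i>j$. Its exchange matrix $B(\beta)$ has entries
$$b_{ij}=\big(\langle\beta_j,\beta_i\rangle-\langle\beta_i,\beta_j\rangle\big)/d(\beta_i).$$
If $E$ is the Euler matrix in a triangular basis, the classical formula $c:=s_{\beta_1}\cdots s_{\beta_n}=-E^{-1}E^T$ says that
$$\langle x,cy\rangle=-\langle y,x\rangle. \tag{1}$$
So all triangular bases give the same $c$.

A *slice* is a triangular basis $\Pi=(\alpha_i)$ such that $\big((\alpha_i,\alpha_j)/d(\alpha_i)\big)$ is a generalized Cartan matrix. Then $B(\Pi)$ is acyclic. Every acyclic matrix arises this way: order it so that $b_{ij}\ge0$ for $i<j$, and put $\langle\alpha_i,\alpha_i\rangle=d_i$ and $\langle\alpha_i,\alpha_j\rangle=-d_ib_{ij}$ for $i<j$. A slice is a set of simple roots for a system $R$ of real roots. "Root" always means real root.

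A *seed basis for $\Pi$* is a triangular basis of roots such that:

- **(S1)** the positive roots precede the negative roots;
- **(S2)** $(\beta_i,\beta_j)\le0$ whenever $i\ne j$ and $\beta_i,\beta_j$ have the same sign.

**Theorem 2.1** (Speyer–Thomas [ST]). *Up to order, the seed bases for $\Pi$ are exactly the sets of $c$-vectors of the seeds with initial matrix $B(\Pi)$. The exchange matrix of such a seed is $B(\beta)$.*

This combines [ST, Theorems 1.1 and 1.4]. The first shows that the $c$-vectors are the classes of an exceptional sequence, which can be ordered with the positive classes first. The second says that roots are the $c$-vectors of a seed if and only if they satisfy (S1), (S2) and their reflections multiply to $c$. The last condition follows from triangularity by (1).

Thus **$B$ is mutation-acyclic if and only if $B=B(\beta)$ for a seed basis $\beta$ of some slice.**

Give an arrow $i\to j$ of $B(\beta)$ *degree* $1$ if $\beta_i$ is negative and $\beta_j$ is positive, and degree $0$ otherwise. By (S1) and (S2), the arrows of degree $1$ are exactly those going backwards in the order. Hence, with $d_i=d(\beta_i)$,
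$$\big(\langle\beta_i,\beta_j\rangle,\langle\beta_j,\beta_i\rangle\big)=\begin{cases}(-d_ib_{ij},\,0)&\text{if }\deg(i\to j)=0,\\ (0,\,d_ib_{ij})&\text{if }\deg(i\to j)=1.\end{cases}\tag{2}$$
Both pairings vanish for non-adjacent vertices. In the language of [GM], the arrows of degree $1$ are the positive arrows.

Mutation at $k$ sends $\beta_k$ to $-\beta_k$ and every other $\beta_j$ to $\beta_j+\max(\pm b_{kj},0)\beta_k$, where $\pm$ is the sign of $\beta_k$. By (2), this rule reads:

**(M)** *Apply $s_{\beta_k}$ to $\beta_k$ and its out-neighbours if $\beta_k$ is positive, and to $\beta_k$ and its in-neighbours if $\beta_k$ is negative.*

An *elementary move* replaces one basis vector $\beta_i$ by $s_{\beta_j}\beta_i$, where $j=i$ is allowed. Let $R(\beta)$ be the orbit of $\{\beta_i\}$ under the group generated by the $s_{\beta_i}$. Elementary moves preserve $R(\beta)$. By (M), every seed basis has $R(\beta)=R$.

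Finally, if $(\alpha,\beta_2,\dots,\beta_n)$ is triangular, direct substitution gives
$$\langle s_\alpha\beta_i,s_\alpha\beta_j\rangle=\langle\beta_i,\beta_j\rangle,\qquad \langle\alpha,s_\alpha\beta_i\rangle=0,\qquad \langle s_\alpha\beta_i,\alpha\rangle=-\langle\alpha,\beta_i\rangle. \tag{3}$$
A source $\alpha$ of a slice $\Pi$ can be placed first. By (3), $s_\alpha\Pi=(s_\alpha\alpha_2,\dots,s_\alpha\alpha_n,-\alpha)$ is again a slice, with the arrows at $\alpha$ reversed. We call this *reflection at a source*. Its inverse is *reflection at a sink*. Among all roots, only $\pm\alpha$ change sign.

## 3. The axis of a Coxeter element

Let $\Pi$ be a connected slice not of finite type. Write $\hat\gamma=\gamma/\sqrt{d(\gamma)}$ for a root $\gamma$. In the basis $\hat\alpha_i$ the Euler matrix is $E=I-N$, where $N_{ij}=a_{ij}$ if $i\to j$ and $N_{ij}=0$ otherwise. Here $a_{ij}=a_{ji}=\sqrt{|b_{ij}b_{ji}|}$.

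This section uses only that the edge weights $a_{ij}$ are real numbers $\ge1$. It therefore also applies to any infinite irreducible Coxeter group, with $a_{ij}=2\cos(\pi/m_{ij})$.

Put $M(t)=E+tE^T=(1+t)I-(N+tN^T)$. We choose an ordered ring $K$, an ordered group $\Gamma$ of positive units, an element $\rho>1$ of $\Gamma$, and vectors $u,v$ with $M(\rho)u=0=M(\rho)^Tv$.

**Indefinite type.** Take $K=\mathbb R$ and $\Gamma=\mathbb R_{>0}$. The spectral radius of $(N+tN^T)/(1+t)$ exceeds $1$ at $t=1$. It tends to $0$ as $t\to\infty$, because $N$ is nilpotent. Let $\rho>1$ be the largest $t$ at which it equals $1$. Then $\rho$ is the largest real root of $\det M(t)$. By Perron–Frobenius, the two kernels are spanned by strictly positive vectors $u$ and $v$. These vectors are classical; see [dPT, R].

**Affine type.** Take $K=\mathbb R[\varepsilon]/(\varepsilon^2)$, ordered with $\varepsilon$ a positive infinitesimal. Take $\Gamma=1+\varepsilon\mathbb R$ and $\rho=1+\varepsilon$. Let $\delta>0$ span the kernel of $M(1)$. As $\delta^TE\delta=0$, we can solve $M(1)\zeta=E\delta$. Put $u=\delta+\varepsilon\zeta$ and $v=\delta-\varepsilon\zeta$. Expanding in $\varepsilon$ shows that the two kernels are $Ku$ and $Kv$.

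In both cases the coordinates $u_i,v_i$ are positive units, and $\theta_i:=u_i/v_i$ lies in $\Gamma$. In invariant form,
$$\langle x,u\rangle=-\rho\langle u,x\rangle,\qquad \langle v,x\rangle=-\rho\langle x,v\rangle. \tag{4}$$

**Lemma 3.1.** *If $i\to j$, then $\theta_i<\theta_j$. Moreover, every edge weight is at most $1+\rho$.*

*Proof.* Let $P=N+\rho N^T$, so that $Pu=(1+\rho)u$ and $P^Tv=(1+\rho)v$. For adjacent $k,l$, put $y_{kl}=u_l/u_k$ if $k\to l$, and $y_{kl}=\rho u_l/u_k$ if $l\to k$. Then
$$y_{kl}y_{lk}=\rho,\qquad \sum_l a_{kl}y_{kl}=1+\rho .$$
One of $y_{kl},y_{lk}$ is at least $1$, which gives the bound on the weights.

Let $k_0,k_1,\dots,k_r=k_0$ be a cycle in the underlying simple graph, and suppose $y_{k_0k_1}\le1$. Then $y_{k_1k_0}\ge\rho$. Since all weights are at least $1$, the equation at $k_1$ forces $y_{k_1k_2}\le1$. Continuing around the cycle, the product of all the $y_{k_sk_{s+1}}$ is at most $1$. But this product equals $\rho^e$, where $e$ is the number of arrows traversed backwards, and $e\ge1$ by acyclicity. This is a contradiction.

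So $u_j>u_i$ for every arrow $i\to j$ lying on a cycle. Applying this to the opposite quiver gives $v_i>v_j$. Hence $\theta_i<\theta_j$.

If instead $i\to j$ is a bridge, sum $v_k(Pu)_k-u_k(P^Tv)_k=0$ over the vertices on the side of $i$. The internal edges cancel, leaving $a_{ij}(v_iu_j-\rho u_iv_j)=0$. Thus $\theta_j=\rho\theta_i$. ∎

Define functionals
$$p(x)=\langle u,x\rangle,\qquad q(x)=\langle x,v\rangle,\qquad h_m=p+mq\quad(m\in\Gamma).$$
By (1) and (4),
$$p\circ c=\rho p,\qquad q\circ c=\rho^{-1}q. \tag{5}$$
In affine type, for $m=1+\varepsilon z$,
$$q(x)=\langle x,\delta\rangle-\varepsilon\langle x,\zeta\rangle,\qquad h_m(x)=\varepsilon\big((z+1)\langle x,\delta\rangle-2\langle x,\zeta\rangle\big), \tag{6}$$
and we identify $h_m$ with the real functional $h_m/\varepsilon$.

Call $m$ *generic* if it lies in none of the $n$ progressions $\theta_i\rho^{2\mathbb Z+1}$.

**Theorem 3.2.** *For every generic $m$ there is a slice $\Pi_m$ on which $h_m$ is strictly positive. It is obtained from $\Pi$ by reflections at sources and sinks. In $\Pi_m$, the vectors $u,v$ have positive coordinates, and their ratios satisfy*
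$$m/\rho<\theta_i<m\rho\quad\text{for all }i. \tag{7}$$

*Proof.* Reflection at a source $i$ changes only the $i$-th coordinate of a vector $x$, replacing it by $\sum_{i\to k}a_{ik}x_k-x_i$. By the eigenvector equations, it replaces $u_i$ by $\rho u_i$ and $v_i$ by $v_i/\rho$. So it multiplies $\theta_i$ by $\rho^2$. Reflection at a sink divides $\theta_i$ by $\rho^2$.

By Lemma 3.1, a vertex with least $\theta_i$ is a source, and one with greatest $\theta_i$ is a sink. Reflect at the former while its ratio is below $m/\rho$, and at the latter while its ratio is above $m\rho$. After finitely many steps (7) holds.

In the resulting slice put $p_i=p(\hat\alpha_i)$ and $q_i=q(\hat\alpha_i)$. The definitions and (4) give
$$p_i=u_i-\sum_{k\to i}a_{ik}u_k,\qquad \rho p_i=\sum_{i\to k}a_{ik}u_k-u_i,$$
$$q_i=v_i-\sum_{i\to k}a_{ik}v_k,\qquad \rho q_i=\sum_{k\to i}a_{ik}v_k-v_i.$$
Therefore
$$p_i+\rho\theta_iq_i=\sum_{k\to i}a_{ik}v_k(\theta_i-\theta_k),\qquad \rho p_i+\theta_iq_i=\sum_{i\to k}a_{ik}v_k(\theta_k-\theta_i).$$
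By Lemma 3.1 both sums are nonnegative, and at least one is positive since $i$ has a neighbour. So the affine function $m'\mapsto p_i+m'q_i$ is nonnegative at both ends of $[\theta_i/\rho,\rho\theta_i]$ and positive at one of them. By (7), $m$ lies in the interior of this interval. Hence $h_m(\alpha_i)>0$. ∎

The slice $\Pi_m$ is the unique set of simple roots of $R$ on which $h_m$ is positive. By (7), it is constant on any interval of generic parameters.

*Proof of Theorem C.* Orient the Coxeter graph according to $c$. The rays spanned by the $h_m$ form an open projective segment. By (5), $h_m\circ c=\rho h_{m/\rho^2}$, so $c$ translates along it. For generic $m$, the point $h_m$ lies in the open chamber of $\Pi_m$. The other parameters form a discrete set, and their points lie in closures of these chambers. Each $\Pi_m$ is triangular, so its reflections multiply to $c$ by (1). ∎

**Lemma 3.3.** *For every root $\gamma$ we have $q(\gamma)\ne0$, and $h_m(\gamma)$ has the sign of $q(\gamma)$ for all large $m\in\Gamma$. In indefinite type, $\langle u,v\rangle>0$.*

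*Proof.* Fix a generic $m$. By Theorem 3.2, $|h_m|$ is bounded below on $R$ by a positive real number. The affine case now follows from (6).

In indefinite type, $q(\gamma)=0$ would give $h_m(c^{-k}\gamma)=\rho^{-k}p(\gamma)\to0$, which is impossible. The claim about large $m$ follows. Finally, (4) gives $\langle u,u\rangle=0$, so $m\langle u,v\rangle=h_m(u)>0$. ∎

## 4. Recovering the Euler form from $B$

By (2), it suffices to recover the degrees of the arrows. We first find them up to a coboundary.

The degree of a traversed cycle is the sum of the degrees of its arrows, with a minus sign for arrows traversed backwards. For quivers, the next lemma is contained in [FN, N]. Modulo $2$ it is Seven's admissibility condition [Se], which in Dynkin type is the absence of dangerous cycles in [GM].

**Lemma 4.1.** *For any seed basis, an oriented chordless cycle, traversed forwards, has degree $1$. A non-oriented chordless cycle has degree $0$.*

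*Proof.* By (2), an arrow $i\to j$ has $(\beta_i,\beta_j)=-(-1)^{\deg(i\to j)}d_ib_{ij}$. A path $i\to k\to j$ has degree $0$ or $1$, since $\beta_k$ cannot have both signs. Mutation at $k$ reflects exactly one of $\beta_i,\beta_j$, so
$$(\beta_i',\beta_j')=(\beta_i,\beta_j)-(\beta_i,\beta_k)(\beta_k,\beta_j)/d_k. \tag{8}$$

An oriented triangle has an arrow going backwards in the order. No two consecutive arrows have degree $1$, so the triangle has degree $1$.

For a triangle $i\to k\to j$, $i\to j$, we have $b'_{ij}=b_{ij}+b_{ik}b_{kj}$. So there is no cancellation in (8). This means that the path and the arrow have the same degree, and the triangle has degree $0$.

Now take a longer chordless cycle, and use induction on its length. Suppose it contains a path $i\to k\to j$, and mutate at $k$. By (8), the new arrow $i\to j$ has the degree of that path. The pairings along the rest of the cycle are unchanged. Omitting $k$ gives a shorter chordless cycle of the same degree, which is oriented exactly when the original one was.

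If there is no such path, the cycle alternates. Mutate at one of its sources $k$. The two arrows at $k$ are reversed. By (M), their degrees either both remain $0$ or are both replaced by their complements. In either case the degree of the cycle is unchanged. The cycle is still chordless and non-oriented, and the previous case applies. ∎

Next we remove the ambiguity by moving the initial slice far along the axis.

**Proposition 4.2.** *Let $B$ be mutation equivalent to $B(\Pi)$, with $\Pi$ connected and not of finite type. There is a basis $\beta$ with $B(\beta)=B$ such that:*

1. *$\beta$ is a seed basis for $\Pi_m$ whenever $m$ is generic and $h_m(\beta_i)$ has the sign of $q(\beta_i)$ for all $i$;*
2. *all coordinates of $v$ in the basis $\beta$ are negative.*

*Proof.* Start with a seed basis $\beta$ for $\Pi$ with $B(\beta)=B$. Let $\alpha$ be a source of $\Pi$. Then $\langle x,\alpha\rangle/d(\alpha)$ is the $\alpha$-coordinate of $x$ in $\Pi$. We construct a seed basis for $s_\alpha\Pi$ with the same exchange matrix.

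*Case 0: neither of $\pm\alpha$ belongs to $\beta$.* No signs change, and we keep $\beta$.

*Case 1: $\beta_j=-\alpha$.* For a negative $\beta_i$ with $i<j$ we have $(\beta_i,\beta_j)=-\langle\beta_i,\alpha\rangle\ge0$. By (S2) this pairing vanishes, so $\beta_j$ can be placed first among the negative roots. For a positive $\beta_i$ we have $(\beta_i,\beta_j)=-\langle\beta_i,\alpha\rangle\le0$. Hence the same vectors form a seed basis for $s_\alpha\Pi$, in which $\beta_j$ is the last positive root.

*Case 2: $\beta_j=\alpha$.* For $i<j$, the root $\beta_i$ is positive and $(\beta_i,\alpha)=\langle\beta_i,\alpha\rangle\ge0$. By (S2) this vanishes, so we may take $j=1$. Put
$$\beta'=(s_\alpha\beta_2,\dots,s_\alpha\beta_n,\alpha).$$
By (3), $\beta'$ is triangular and has the same exchange matrix. The sign of $s_\alpha\beta_i$ for $s_\alpha\Pi$ equals the sign of $\beta_i$ for $\Pi$, and $\alpha$ is now negative. This gives (S1). A negative $\beta_i$ has $\alpha$-coordinate zero, because $\langle\beta_i,\alpha\rangle=0$. Hence $(\beta_i,\alpha)\ge0$, so $(s_\alpha\beta_i,\alpha)\le0$. This gives (S2).

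In Case 2, the coordinate of $v$ at the basis vector $\alpha$ changes from $\langle v,\alpha\rangle/d(\alpha)>0$ to $\langle\alpha,v\rangle/d(\alpha)$, which is negative by (4). Its other coordinates are unchanged. So Case 2 occurs at most $n$ times in any sequence of source reflections.

Now reflect forever at a vertex with least $\theta_i$. The basis $\beta$ eventually stabilizes. By the proof of Theorem 3.2, the sequence passes through $\Pi_m$ for every large generic $m$. So the final $\beta$ is a seed basis for all such $\Pi_m$, and by Lemma 3.3 its signs there are those of $q(\beta_i)$. Conditions (S1) and (S2) depend on the slice only through these signs. This proves (1).

For (2), use coordinates in $\beta$. The Euler matrix $E$ is block upper triangular, with diagonal blocks $E_+$ and $E_-$ for the positive and negative roots. By (S2), each block is triangular with positive diagonal and nonpositive off-diagonal entries. Its inverse is therefore nonnegative with positive diagonal. By (4), the vector $(q(\beta_i))_i$ equals both $Ev$ and $-\rho^{-1}E^Tv$. Hence
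$$v_-=E_-^{-1}q_-<0,\qquad v_+=-\rho\,(E_+^T)^{-1}q_+<0 .\qquad ∎$$

We call such a $\beta$ *stable*.

**Proposition 4.3.** *Let $B$ be connected and mutation-acyclic, and let $(d_i)$ be its least positive integer symmetrizer. In polynomial time one can compute from $B$ the matrix $((\beta_i,\beta_j))$ of a seed basis, up to changing signs of the $\beta_i$. In particular one can decide whether the type is finite, affine or indefinite. In the last two cases one can compute the Euler matrix of a stable basis. This matrix depends only on $B$.*

*Proof.* First find a basis of the rational cycle space consisting of chordless cycles. Start with the fundamental cycles of a spanning tree. A chord splits a basis cycle into two shorter cycles, and one of them can replace it in the basis. The total length decreases, so this takes polynomial time.

By linear algebra, find the unique function $g$ on arrows that vanishes on the spanning tree and has the sums prescribed by Lemma 4.1 on these cycles. For any seed basis with exchange matrix $B$, the functions $g$ and $\deg$ have the same sum on every cycle. Hence
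$$g(i\to j)=\deg(i\to j)+f_j-f_i$$
for some integers $f_i$. Summing along the tree shows that $|g|\le n$.

Define $M_g(t)$ to have diagonal entries $(1+t)d_i$ and, for each arrow $i\to j$,
$$M_g(t)_{ij}=-d_ib_{ij}(-t)^{g(i\to j)},\qquad M_g(t)_{ji}=-d_ib_{ij}\,t\,(-t)^{-g(i\to j)},$$
with all other entries zero. If $E$ is the Euler matrix of the seed basis, then (2) gives
$$M_g(t)=\Delta(t)^{-1}(E+tE^T)\Delta(t),\qquad \Delta(t)=\operatorname{diag}\big((-t)^{f_i}\big).$$
So $M_g(1)$ is the Gram matrix of the roots $(-1)^{f_i}\beta_i$, and it determines the type. In indefinite type, $\rho$ is the largest real root of $\det M_g(t)$.

In affine or indefinite type, take the seed basis to be stable. Compute a generator $v'$ of the kernel of $M_g(\rho)^T$ over $K$. It is a unit multiple of $\Delta(\rho)v$. All coordinates of $v$ are negative, so
$$(-1)^{\deg(i\to j)}=(-1)^{g(i\to j)}\operatorname{sgn}(v_i')\operatorname{sgn}(v_j').$$
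This determines the degrees, and then (2) determines $E$.

In affine type the computation is rational linear algebra. In indefinite type, take $v'$ to be a nonzero column of the adjugate. We use the standard Liouville bound:

**(L)** *Let $\rho$ be a real root of a nonzero integer polynomial, and let $F\in\mathbb Z[t]$. If both polynomials have polynomially bounded degree and small coefficients, then $F(\rho)$ is zero or moderate.*

A real root can be approximated to polynomially many bits in polynomial time. So (L) lets us find all the required signs. ∎

## 5. Finding simple roots in polynomial time

The goal of this section is the following statement. Here only the symmetric form is used.

**Proposition 5.1.** *Let $R$ be the real root system of a symmetrizable generalized Cartan matrix, with simple roots $\Pi$. Let $\beta$ be a basis of the root lattice with $R(\beta)=R$, and let $h$ be an integer functional that is positive on $\Pi$. Given the Gram matrix of $\beta$ and the values $h(\beta_i)$, one can compute $\Pi$ in polynomial time. Every change of basis made by the algorithm is a composition of elementary moves.*

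Reducing one reflection at a time, as in Dyer's treatment of reflection subgroups [D], can take exponentially long. We first accelerate the numbers game, and then use a product potential in the spirit of LLL lattice reduction.

### A fast numbers game

The Gram matrix $S$ of normalized simple roots has diagonal entries $2$. Its off-diagonal entries have the form $-\sqrt k$ with $k\in\mathbb Z_{\ge0}$.

**Lemma 5.2.** *There is an absolute constant $c_0\in(0,1]$ such that the following holds, with $\nu=c_0/r^2$, for every connected such $S$ of size at most $r$.*

- *In finite type, the least eigenvalue is at least $\nu$.*
- *In affine type, the second least eigenvalue is at least $\nu$, and the entries of the positive null vector differ by a factor of at most $6$.*
- *In indefinite type, the least eigenvalue is at most $-\nu$.*

*Proof.* In finite type the least eigenvalue is $2-2\cos(\pi/\mathsf h)$, where the Coxeter number satisfies $\mathsf h\le\max(30,2r)$. The affine eigenvalue bound follows by deleting a vertex and interlacing. The null vectors are read from the affine diagrams.

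An indefinite diagram yields an affine diagram $S^0$, on a vertex subset $I$, after deleting vertices and lowering weights [H, §2.7]. Scale the null vector $\delta$ of $S^0$ to have entries in $[1,6]$. If $S_I\ne S^0$, some weight was lowered by at least $\sqrt5-2$, so $\delta^TS\delta\le-2(\sqrt5-2)$. Otherwise $I$ has a neighbour outside it. Give that neighbour the coordinate $1/2$; the resulting vector $y$ has $y^TSy\le-1/2$. Both test vectors have squared length at most $36r$. ∎

**Lemma 5.3.** *Let $\sigma_1,\dots,\sigma_r$ be linearly independent roots with pairwise nonpositive products. Let $W'$ and $R'$ be the Weyl group and root system they generate. Let $f$ be an integer functional that vanishes nowhere on $R'$, and suppose that*
$$X=\sum_{\sigma\in R'_+,\ f(\sigma)<0}|f(\sigma)|$$
*is finite. If $X$ and the input data are small, then one can compute in polynomial time the element $w\in W'$ with $f(w\sigma_j)>0$ for all $j$. It is given as a word in the $s_{\sigma_j}$ of small length. The matrix of any specified prefix or suffix of this word can be computed in polynomial time.*

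*Proof.* Let $S$ be the Gram matrix of the $\hat\sigma_j$. Adjoin a formal vector $\lambda$ with $\lambda_j:=(\lambda,\hat\sigma_j)=f(\hat\sigma_j)$. If $\lambda_j<0$, we may *fire* $j$, replacing $\lambda$ by $s_{\sigma_j}\lambda=\lambda+|\lambda_j|\hat\sigma_j$.

Each firing removes exactly one of the positive roots on which $\lambda$ is negative. So every play terminates, at the same dominant vector $\mu$, and the fired reflections spell $w$.

At any time write $\mu-\lambda=\sum x_j\hat\sigma_j$. Then $x_j\ge0$ is the amount still to be fired at $j$. Initially $\sum x_j\le X$. Until the end, $\sum x_j\ge\min_j d(\sigma_j)^{-1/2}$. Since $\lambda$ and $\mu$ have the same norm,
$$\mu_j-\lambda_j=(Sx)_j,\qquad \sum_jx_j(\lambda_j+\mu_j)=0. \tag{9}$$
The first identity shows that all positions are uniformly small.

*Allowed steps.* We allow two kinds of step:

- a single firing;
- playing to the end inside $J$, where $J$ is a connected component of affine type of some set $\{j:\lambda_j\le t\}$.

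There are at most $r+r^2$ candidate steps.

A step of the second kind moves a point of Euclidean space into the fundamental alcove of the affine Weyl group $W_J$. To compute it, round the point to the translation lattice, using the usual basis of that lattice. The translated point is separated from the alcove by only polynomially many walls in $r$, so we finish by single firings. The basic translations also have words of polynomial length. Thus the step is a product of polynomially many short words, raised to small exponents. Translations act by unipotent matrices, so all partial products are small and computable by repeated squaring.

Among all candidates, we choose the step whose fired vector has the largest maximal coordinate. These comparisons are exact after squaring.

*Progress.* Choose $\tau,\eta>0$, both inverse polynomial in $r$, such that
$$\tau\le1/40,\qquad \eta+2r\tau^2\le\nu/400,\qquad \eta<\nu\tau^2 .$$
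We claim that some candidate fires at least $\frac{\eta}{2r}\max_j x_j$ at one vertex.

Rescale so that $\max x_j=1$. If some $\lambda_j\le-\eta/2r$, a single firing suffices. Otherwise (9) gives
$$\sum_jx_j|(Sx)_j|\le\sum_jx_j(\mu_j+|\lambda_j|)=2\sum_jx_j\max(-\lambda_j,0)\le\eta. \tag{10}$$
Let $J$ be a component of $\{j:x_j\ge\tau\}$ containing a vertex with $x_j=1$. Let $\partial J$ be the set of its outside neighbours, so $x_k<\tau$ for $k\in\partial J$.

For $j\in J$, (10) gives $(S_Jx_J)_j\ge(Sx)_j\ge-(\eta/\tau^2)x_j$. Pairing with the Perron eigenvector shows that the least eigenvalue of $S_J$ is at least $-\eta/\tau^2>-\nu$. So $J$ is not indefinite.

For $k\in\partial J$ we have $\sum_{j\in J}|S_{kj}|x_j\le2x_k-(Sx)_k$. Hence
$$x_J^TS_Jx_J=\sum_{j\in J}x_j(Sx)_j+\sum_{k\in\partial J}x_k\sum_{j\in J}|S_{kj}|x_j\le\eta+2r\tau^2\le\nu/400 .$$
As $\|x_J\|\ge1$, the diagram $J$ is not finite. So $J$ is affine, and $x_J$ lies within $1/20$ of a multiple of the null vector. By Lemma 5.2, for $j\in J$,
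$$x_j\ge\tfrac{19}{120}-\tfrac1{20}>\tfrac1{10}.$$
By (10), $|\lambda_j|\le10\eta\le1/40$ on $J$.

On the other hand, if $k\in\partial J$ is adjacent to $j\in J$, then
$$\lambda_k\ge-(Sx)_k\ge x_j-2x_k>x_j-2\tau. \tag{11}$$
This exceeds $1/20$. So $J$ is a component of $\{j:\lambda_j\le1/40\}$, and playing to the end inside $J$ is a candidate step.

Suppose that after this step $x_j>2\tau$ for all $j\in J$. Continue playing in any way. Some vertex of $J$ must still fire, so consider the first firing in $J\cup\partial J$. Until then, the numbers $\lambda_j>0$ and $x_j$ for $j\in J$ are unchanged. So the fired vertex is some $k\in\partial J$. But (11) remains valid, since $x_k$ never increases, and it gives $\lambda_k>0$. This is a contradiction.

The step therefore fires at least $1/10-2\tau\ge1/20$ at some vertex, which proves the claim.

Each step thus multiplies $\sum x_j$ by at most $1-\eta/2r^2$, so there are polynomially many steps. Concatenating their words gives the required word. ∎

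### Proof of Proposition 5.1

A root is positive exactly when $h$ is positive on it, and then its height is at most its $h$-value. So $\beta$ has small coordinates in $\Pi$. The change of basis is unimodular, so $\Pi$ has small coordinates in $\beta$. Consequently every root with small $h$-value has small coordinates.

We work in rounds. At the start of a round, make all $\beta_i$ positive, and sort them so that the numbers $H_i=h(\hat\beta_i)$ are nondecreasing. We then treat $k=2,\dots,n$ in turn, maintaining the following invariant:

*The roots $\beta_1,\dots,\beta_{k-1}$ are positive, have pairwise nonpositive products, and satisfy $h(\hat\beta_j)\le H_j$.*

Let $W'$ be the group generated by their reflections, and put $\gamma=\beta_k$. Apply Lemma 5.3 to $\beta_1,\dots,\beta_{k-1}$ with $f=h\circ s_\gamma$. To bound $X$, note that the positive roots made negative by $s_\gamma$ are permuted by $-s_\gamma$, and that their sum is $\operatorname{ht}(\gamma^\vee)\gamma$. Hence $X\le\operatorname{ht}(\gamma^\vee)h(\gamma)$, which is small. We obtain $w\in W'$ such that $s_\gamma w\beta_j$ is positive for all $j<k$.

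**Case (i): $w^{-1}\gamma$ is positive and $(w^{-1}\gamma,\beta_j)\le0$ for all $j<k$.** Replace $\beta_k$ by $w^{-1}\gamma$. Being antidominant, this root has the least $h$-value in its $W'$-orbit. So the invariant is maintained, and we pass to $k+1$.

**Case (ii): otherwise.** We first find $y\in W'$ with $y\gamma$ negative. If $w^{-1}\gamma$ is negative, take $y=w^{-1}$. If not, some $\sigma=w\beta_j$ has $a=(\hat\gamma,\hat\sigma)>0$, and then $a\ge1$. Since $s_\gamma\sigma$ is positive, $h(\hat\sigma)>a\,h(\hat\gamma)$. Hence
$$h(s_\sigma\hat\gamma)=h(\hat\gamma)-a\,h(\hat\sigma)<0,$$
and we take $y=s_\sigma=ws_{\beta_j}w^{-1}$.

Binary search along the word for $y$ gives a small positive root $\gamma'\in W'\gamma$ and an index $l<k$ such that $s_{\beta_l}\gamma'$ is negative. Replace $\beta_k$ by $\gamma'$. Note that $b=(\hat\gamma',\hat\beta_l)>0$.

Define a two-sided sequence of normalized roots by
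$$r_0=\hat\gamma',\qquad r_1=\hat\beta_l,\qquad r_{t+1}=-s_{r_t}r_{t-1}=b\,r_t-r_{t-1}.$$
Consecutive pairs are related by elementary moves, and $(r_t,r_{t+1})=b$. The sequence $h(r_t)$ changes sign, and we can locate a sign change quickly:

- If $b<2$, the sequence has period at most $12$ and contains $-r_0$.
- If $b\ge2$, the $r_t$ are distinct. They cannot all be positive, since $s_{r_0}r_t=-r_{-t}$ and a reflection makes only finitely many positive roots negative. For $b=2$ the values form an arithmetic progression, and one division suffices. For $b\ge\sqrt5$ their absolute values grow by a factor of at least $b-1$ at each step away from the sign change, so it is polynomially many steps away.

At the sign change, after negating one root, we obtain positive roots $\xi,\xi'$ with $(\xi,\xi')<0$. They are the simple roots of the rank two system generated by $\gamma'$ and $\beta_l$. Replace $\gamma',\beta_l$ by $\xi,\xi'$ and end the round.

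The root $\beta_l$ is not simple in this rank two system, because its reflection makes $\gamma'\ne\beta_l$ negative. So $\hat\beta_l=e\hat\xi+e'\hat\xi'$ with $e,e'>0$. In fact $e,e'\ge1$, since each of $e^2,e'^2$ is the product of a root coefficient and the corresponding coroot coefficient. Therefore
$$h(\hat\xi)h(\hat\xi')\le\tfrac14h(\hat\beta_l)^2\le\tfrac14H_lH_k .$$

Thus every round ending in Case (ii) divides $\prod_ih(\hat\beta_i)$ by at least $4$. This product is initially small and is always at least $\prod_i d_i^{-1/2}$. So there are polynomially many rounds. The largest $h(\hat\beta_i)$ does not increase from one round to the next, so the data remain uniformly small.

The last round ends with a basis of positive roots that have pairwise nonpositive products and generate $R$. It is a set of simple roots for $R$ on which $h$ is positive, so it equals $\Pi$. ∎

## 6. Proof of Theorem A

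It remains to produce an integer point in a suitable chamber on the axis.

**Lemma 6.1.** *From the Euler matrix of a stable basis $\beta$, one can compute in polynomial time $n+1$ integer functionals, at least one of which is positive on a slice for which $\beta$ is a seed basis.*

*Proof.* **Affine type.** Compute $\delta$ and $\zeta$ by rational linear algebra, choosing the sign so that $v$ has negative coordinates in $\beta$. By (6) there is a small integer $z_0$ such that, for $z\ge z_0$, each $h_{1+\varepsilon z}(\beta_i)$ has the sign of $q(\beta_i)$.

The non-generic values of $z$ form $n$ arithmetic progressions of difference $2$. So one of the values $z_0+j/(n+1)$, for $0\le j\le n$, is generic. Clear denominators, and apply Theorem 3.2 and Proposition 4.2.

**Indefinite type.** Take $u,v$ to be nonzero columns of the adjugates of $E+\rho E^T$ and of its transpose. Fix their signs by requiring that $v$ have negative coordinates and that $\langle u,v\rangle>0$.

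By (L) and Lemma 3.3, we can choose a small positive integer $m_0$ with
$$m_0>\max_i|p(\beta_i)/q(\beta_i)|,\qquad m_0+2n+2<\rho^2m_0 .$$
The interval $[m_0,m_0+2n+2]$ contains at most $n$ non-generic points. So for one of the $n+1$ values $m=m_0+1,m_0+3,\dots,m_0+2n+1$, the whole interval $(m-1,m+1)$ is generic. Fix this $m$. By Proposition 4.2, $\beta$ is a seed basis for $\Pi_m$.

We claim that $h_m(\alpha)$ is moderate for each $\alpha\in\Pi_m$. By Lemma 3.1, the integer Euler matrix of $\Pi_m$ is small. Let $u^0,v^0$ be kernel vectors obtained from adjugates in that basis, and write $u=\kappa u^0$ and $v=\kappa'v^0$.

By (L), applied in the two bases separately, both $\langle u,v\rangle$ and $\langle u^0,v^0\rangle$ are moderate. So $\kappa\kappa'$ is moderate. By (7) and (L), $\kappa/\kappa'$ is moderate. Hence $\kappa$ and $\kappa'$ are moderate. By (L) again, each of $p(\alpha),q(\alpha)$ is zero or moderate.

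Now $h_{m\pm1}(\alpha)\ge0$ by continuity, so $h_m(\alpha)\ge|q(\alpha)|$. If $q(\alpha)=0$, then $h_m(\alpha)=p(\alpha)>0$. This proves the claim.

Each $\beta_i$ has coordinates of one sign in $\Pi_m$, and $h_m(\beta_i)$ is small. By the claim, these coordinates are small. Inverting, **$\Pi_m$ has small coordinates in the basis $\beta$.**

Finally, choose integers $h(\beta_i)$ within $1$ of $T\,h_m(\beta_i)$. For $\alpha\in\Pi_m$, the error $|h(\alpha)-Th_m(\alpha)|$ has a small bound independent of $T$. So $h$ is positive on $\Pi_m$ for $T=2^{P(L)}$, with a suitable universal polynomial $P$. We output this $h$ for each of the $n+1$ values of $m$. ∎

The bound in bold already gives decidability by exhaustive search. Section 5 is needed only for the running time.

### The algorithm

Mutation preserves connected components, so assume that $B$ is connected. Run each subroutine for at most the polynomial time proved above. Reject if Step 1 or Step 3 fails or runs out of time.

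1. Compute $(d_i)$, $g$ and $M_g(t)$ as in Proposition 4.3.
2. If $M_g(1)$ is positive definite, accept if every chordless cycle is oriented, and reject otherwise.
3. Otherwise, compute the degrees and the Euler matrix $E$ as in Proposition 4.3. Let $\beta$ be the standard basis of $\mathbb Z^n$ with this form. Compute the functionals of Lemma 6.1.
4. For each functional, run the algorithm of Proposition 5.1. Accept if, for some output $\Pi$, the two bases can be ordered so that $\Pi$ is a slice and $\beta$ is triangular and satisfies (S1) and (S2) for $\Pi$. Otherwise reject.

The orderings in Step 4 are found by topological sorting. The test in Step 2 is also polynomial. Indeed, a non-oriented chordless cycle exists exactly when some vertex $k$ has two out-neighbours joined by a path whose interior avoids $k$ and all neighbours of $k$.

**Soundness.** By [BGZ, Theorem 1.2], $B$ has finite type if and only if all its chordless cycles are oriented and it has a positive quasi-Cartan companion. In Step 2, $\operatorname{diag}(d_i)^{-1}M_g(1)$ is such a companion. So acceptance there implies finite type, and hence mutation-acyclicity.

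In Step 4 we have $B(\beta)=B$ by (2), whatever degrees were computed. The basis $\Pi$ was obtained from $\beta$ by elementary moves, so the $\beta_i$ are roots for $\Pi$. Acceptance therefore means that $\beta$ is a seed basis for $\Pi$. By Theorem 2.1, $B$ is mutation equivalent to the acyclic matrix $B(\Pi)$. We output $B(\Pi)$ and the coordinates of $\beta$ in $\Pi$.

**Completeness.** Let $B$ be mutation-acyclic. If its type is affine or indefinite, then Proposition 4.3, Lemma 6.1 and Proposition 5.1 show that Step 4 accepts.

If its type is finite, Step 2 accepts by [BGZ]. To produce the output in this case, use the basis of roots with Gram matrix $M_g(1)$. This integer matrix is positive definite, so all coordinates of roots are less than some small integer $T$ in absolute value. The functional $(1,T,\dots,T^{n-1})$ vanishes on no root, and so it is positive on some set of simple roots. Proposition 5.1 finds that set. All orientations of a Dynkin tree are mutation equivalent, so we output any one of them. ∎

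## 7. Proof of Corollary B

We first show that two mutation equivalent connected acyclic matrices are related, up to relabelling, by reflections at sources and sinks. For quivers this is a theorem of Caldero and Keller [CK]. In finite type it follows from the classification.

In the remaining cases, let $B$ be any matrix in the class. By Proposition 4.3, $B$ determines the Euler form of a stable basis $\beta$. So it determines $R=R(\beta)$, the functionals $h_m$ up to scaling and reparametrization, and hence the slices $\Pi_m$. By Theorem 3.2, the matrices $B(\Pi_m)$ are obtained by reflections from whichever acyclic matrix in the class we started with. This proves the assertion. In particular, the generalized Cartan matrix in Theorem A is an invariant of $B$.

Next, each reflection class of a connected acyclic matrix contains exactly one orientation whose only source is a prescribed vertex $k$. This is well known, and the proof is short.

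For existence, keep reflecting at sources other than $k$. The numbers of reflections at adjacent vertices differ by at most one, so the process stops within $n^2$ steps.

For uniqueness, let $f_i$ be the signed number of reflections at $i$ in a passage between two such orientations. An arrow $i\to j$ of the first orientation has $f_i\ge f_j$. Every vertex is reachable from $k$, so $f_k$ is maximal. By symmetry it is also minimal. Hence $f$ is constant and the orientations agree.

Given two matrices, apply Theorem A to both. If only one is mutation-acyclic, they are inequivalent. Otherwise compare their acyclic representatives component by component. Two components are equivalent exactly when the normal form of the first, at a fixed vertex, is isomorphic to the normal form of the second at some vertex. These are polynomially many isomorphism tests of edge-labelled digraphs, which reduce to graph isomorphism.

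Conversely, given a connected graph, subdivide every edge and orient both halves away from the new vertex. This gives an acyclic quiver. If two such quivers are mutation equivalent, their underlying graphs are isomorphic by the assertion above. The original graphs are then isomorphic as well: unless the graph is a cycle, the original vertices form the side of the bipartition that contains a vertex of degree other than $2$. Isomorphic graphs clearly give isomorphic quivers. So graph isomorphism reduces to the problem in Corollary B. ∎

## References

- [ABBS] I. Assem, M. Blais, T. Brüstle, A. Samson, *Mutation classes of skew-symmetric 3×3-matrices*, Comm. Algebra 36 (2008).
- [AHJL] K. Armstrong-Williams, E. Hirst, B. Jackson, K.-H. Lee, *Mutation-acyclicity in rank four is decidable but not semialgebraic*, arXiv:2610.36179.
- [BBH] A. Beineke, T. Brüstle, L. Hille, *Cluster-cyclic quivers with three vertices and the Markov equation*, Algebr. Represent. Theory 14 (2011).
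- [BGZ] M. Barot, C. Geiss, A. Zelevinsky, *Cluster algebras of finite type and positive symmetrizable matrices*, J. London Math. Soc. 73 (2006).
- [CK] P. Caldero, B. Keller, *From triangulated categories to cluster algebras II*, Ann. Sci. École Norm. Sup. 39 (2006).
- [D] M. Dyer, *Reflection subgroups of Coxeter systems*, J. Algebra 135 (1990).
- [DC] E. S. Dias, D. Castonguay, *Polynomial recognition of cluster algebras of finite type*, arXiv:1507.03844.
- [DPS] E. Delucchi, G. Paolini, M. Salvetti, *Dual structures on Coxeter and Artin groups of rank three*, arXiv:2206.14518.
- [dPT] J. A. de la Peña, M. Takane, *Spectral properties of Coxeter transformations and applications*, Arch. Math. 55 (1990).
- [FN] S. Fomin, S. Neville, *Cyclically ordered quivers*, arXiv:2406.03604.
- [FT] A. Felikson, P. Tumarkin, *Acyclic cluster algebras, reflection groups, and curves on a punctured disc*, arXiv:1709.10360.
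- [GM] J. Grant, D. Morigi, *Mutation of signed valued quivers and presentations of simple complex Lie algebras*, arXiv:2403.14595.
- [H] J. Humphreys, *Reflection Groups and Coxeter Groups*, Cambridge University Press, 1990.
- [K] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.
- [N] S. Neville, *Mutation-acyclic quivers are totally proper*, arXiv:2409.17832.
- [P] G. Paolini, *The dual approach to the K(π,1) conjecture*, arXiv:2112.05255.
- [PS] G. Paolini, M. Salvetti, *Proof of the K(π,1) conjecture for affine Artin groups*, arXiv:1907.11795.
- [R] C. M. Ringel, *The spectral radius of the Coxeter transformations for a generalized Cartan matrix*, Math. Ann. 300 (1994).
- [Se] A. Seven, *Cluster algebras and symmetric matrices*, Proc. Amer. Math. Soc. 143 (2015).
- [So] D. Soukup, *Complexity of quiver mutation equivalence*, arXiv:2306.03232.
- [ST] D. Speyer, H. Thomas, *Acyclic cluster algebras revisited*, arXiv:1203.0277.
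- [Wa] M. Warkentin, *Exchange graphs via quiver mutation*, Ph.D. thesis, TU Chemnitz, 2014.
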